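# Anosov magnetic flows on surfaces are classified by the SU(∞) Toda equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when two Anosov magnetic flows on a closed oriented surface are smoothly orbit equivalent by a map isotopic to the identity. Up to isotopy and scaling, this happens exactly when they are two time slices of one solution of the hyperbolic SU(∞) Toda equation. The main step is to show that this quasilinear wave equation has a global smooth solution for all Anosov Cauchy data, with no smallness assumption. We deduce global marked action spectrum rigidity for Anosov magnetic surfaces. We also deduce local marked length spectrum rigidity for non-homogeneous systems, with no hypothesis on area or flux.

## 1. Introduction

Let $M$ be a closed connected oriented surface. All data are $C^\infty$. A *magnetic system* is a pair $(g,b)$ consisting of a metric and a real function on $M$. Its *magnetic geodesics* are the unit speed curves of geodesic curvature $b$. They define the *magnetic flow* on $\pi:SM\to M$. We regard $SM$ as the bundle of oriented directions, so that it does not depend on $g$. The system is *Anosov* if this flow is. Let $K$ denote the Gaussian curvature and $\chi$ the Euler characteristic.

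Two systems are *isotopic* if they differ by a diffeomorphism of $M$ isotopic to the identity. A *homothety* replaces $(g,b)$ by $(c^2g,b/c)$ with $c>0$. A system is *homogeneous* if $K$ and $b$ are constant. The *flux* and the homothety invariant *normalized flux* are
$$B=\int_M b\,\mathrm{vol}_g,\qquad \nu=\frac{B}{\sqrt{2\pi|\chi|\,\mathrm{Area}(g)}} .$$
The system is *exact* if $B=0$.

Let $\alpha$ be the contact form of $g$. The generator $F$ of the magnetic flow spans the kernel of
$$\omega=d\alpha-\pi^*(b\,\mathrm{vol}_g).$$
In the Anosov case $\chi<0$, the form $\omega$ is exact, and each nontrivial free homotopy class of $M$ contains exactly one closed magnetic geodesic $\gamma$. This gives three functions on free homotopy classes:

- the *marked length spectrum*;
- the *marked multiplier spectrum*, which records the unstable eigenvalue of the Poincaré map of $\gamma$;
- the *marked action spectrum* $\int_\gamma\tau$, for a chosen primitive $\tau$ of $\omega$.

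If $b\,\mathrm{vol}_g=dA$, one can take $\tau=\alpha-\pi^*A$. This gives the usual action $\mathrm{length}(\gamma)-\int_\gamma A$.

### Previous results

Paternain [P] proved that, in negative curvature and for weak non-exact fields, the longitudinal KAM-cocycle is a coboundary only for homogeneous systems. Dairbekov and Paternain [DP] extended this to all non-exact Anosov systems. In particular, such a flow can be smoothly *conjugate* to a geodesic flow only if it is homogeneous. The underlying problem is to decide how much of $(g,b)$ the dynamics determines. The best results known to us are the following.

1. For $b=0$ the marked length spectrum determines $g$. This is due to Otal [O] and Croke [C] in negative curvature, and to Guillarmou, Lefeuvre and Paternain [GLP] for Anosov surfaces.
2. Echevarría Cuesta [EC] proved that a smooth orbit equivalence isotopic to the identity preserves the marked conformal class. He left open the relation between the two magnetic fields.
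3. Assenza, de Simoi, Marshall Reber and Terek [ADMT] proved that the marked length spectrum, the area and the flux together determine an Anosov system.
4. Beaufort, Muñoz-Thon and Richardson [BMR, Question 1] asked whether the marked action spectrum determines an exact Anosov system. On surfaces they proved this locally, and within a conformal class.

### New results

Consider the evolution equation
$$\partial_t g=-2b\,g,\qquad \partial_t b=K+2b^2. \tag{T}$$
For $g=e^{w}(dx^2+dy^2)$ it reads $(e^w)_{tt}=w_{xx}+w_{yy}$. This is the hyperbolic SU(∞) Toda, or Boyer–Finley, equation [BF, W].

**Theorem A.** *For every Anosov magnetic system $(g_0,b_0)$, equation (T) has a unique smooth solution $(g_t,b_t)$ defined for all $t\in\mathbb R$. There is an isotopy $\Phi_t$ of $SM$ with $\Phi_0=\mathrm{id}$ and $\Phi_t^*\omega_t=\omega_0$. In particular, all these systems are Anosov and smoothly orbit equivalent.*

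**Theorem B.** *For two Anosov magnetic systems on $M$ the following are equivalent.*

(a) *Their flows are related by a smooth orbit equivalence isotopic to the identity.*

(b) *They have the same marked multiplier spectrum.*

(c) *For some choice of primitives, their marked action spectra differ by a constant factor $c>0$.*

(d) *Up to isotopy and homothety, they lie on the same trajectory of (T).*

*Up to isotopy and homothety, each equivalence class contains exactly one system of each normalized flux $\nu\in(-1,1)$. In particular it contains exactly one exact system.*

Orbit equivalences are always required to preserve the direction of the flow.

**Theorem C.** *Two Anosov systems with the same flux and the same marked action spectrum, for some choice of primitives, are isotopic. If two exact Anosov systems $(g_i,A_i)$ have the same marked action spectrum, then $\phi^*g_2=g_1$ and $\phi^*A_2-A_1$ is exact, for some diffeomorphism $\phi$ isotopic to the identity.*

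This answers the question of [BMR] for oriented surfaces. By Theorem A, the flux hypothesis cannot be dropped at any Anosov system.

**Theorem D.** *Let $(g,b)$ be Anosov and not homogeneous. An Anosov system with the same marked length spectrum is determined up to isotopy by its normalized flux, and the values that occur form a closed discrete subset of $(-1,1)$. In particular, every such system that is sufficiently $C^0$-close to $(g,b)$ is isotopic to it.*

We do not decide whether this discrete set can have more than one point.

The trajectory through a hyperbolic metric with $b=0$ is the familiar homogeneous family $g_t=(1+t^2)g_0$, $b_t=-t/(1+t^2)$. Theorem A places *every* Anosov geodesic flow in such a family of non-exact magnetic flows. Thus the rigidity found in [P] fails for smooth orbit equivalence, and Theorem B describes the failure completely. Global smoothness is not a general feature of (T): see the formal analysis of wave breaking on the plane in [MS].

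### Method and credits

A solution of (T) produces a three-parameter family of holomorphic discs in the twistor space of the initial system. The Anosov property makes this family compact on bounded time intervals. Compactness yields a gradient bound for the solution, which rules out shocks.

Proposition 3.1 is a form of the classical Lax pair of the Toda equation (cf. [W]). The use of holomorphic discs for Einstein–Weyl geometry is due to LeBrun and Mason [LM]. Transport twistor spaces are due to Bohr and Paternain [BP1], who also used a magnetic version, together with holomorphic discs, to construct Zoll systems [BP2]. Blow-downs of these spaces are studied in [BMP]. Proposition 7.2 adapts Katok's conformal argument [Ka], as do [ADMT] and [BMR].

## 2. Results used

Let $X,H,V$ be the standard frame of $SM$, so that $F=X+bV$ and $[V,F]=H$. For Anosov magnetic systems we use the following facts.

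**(F1)** The flow is orbit equivalent to the geodesic flow of a hyperbolic metric, by a bi-Hölder homeomorphism isotopic to the identity ([Gh]; see also [EC, §1]). Since $\chi\ne0$, the map $\pi^*:H^1(M;\mathbb R)\to H^1(SM;\mathbb R)$ is an isomorphism.

**(F2)** The weak stable and unstable bundles are $C^1$ [HK] and transverse to $V$ (see [DP, §3]). Hence each weak leaf in $S\widetilde M$ is a graph over the universal cover $\widetilde M$.

**(F3)** The lift of $b\,\mathrm{vol}_g$ to $\widetilde M$ has a primitive $A$ with $\sup|A|<1$. This is the bound $c(g,b\,\mathrm{vol}_g)<1/2$ for Mañé's critical value [BuP].

**(F4)** If two such flows are smoothly orbit equivalent by a map isotopic to the identity, then the metrics are conformal after an isotopy [EC, Theorem 1.1].

**(F5)** Let $G$ be a function and $\eta$ a 1-form on $M$. If $G(x)+\eta_x(v)$ integrates to zero over every closed orbit, then $G=0$ [DP, Theorem B].

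**(F6)** A smooth function with nonnegative integral over every closed orbit is cohomologous to a nonnegative continuous function [LT].

**(F7)** Equal marked length spectra imply a smooth conjugacy isotopic to the identity ([GRH, Theorem 1.1]; see [ADMT, §1]).

We also use two analytic facts.

**(F8)** *Similarity principle.* Let $f$ be smooth on a planar domain, with $|f_{\bar\mu}|\le C|f|$ locally. Then either $f\equiv0$, or near each zero $\mu_0$ it equals $(\mu-\mu_0)^k$ times a continuous nonvanishing function, with $k\ge1$.

**(F9)** *Gromov compactness* [FZ, Theorem 1.1]. Consider holomorphic discs in a symplectic manifold with a tame almost complex structure. Suppose that they lie in a compact set, that their boundaries lie in a compact subset of a totally real submanifold, and that their energies are bounded. Then a subsequence Gromov converges to a stable map, with no loss of energy.

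## 3. The Toda equation preserves the twistor space

Let $(g_t,b_t)$ be a smooth solution of (T) on an interval $I\ni0$, with $\chi<0$. The conformal class is constant. Choose a global conformal coordinate $z=x^1+ix^2$ on $\widetilde M$ and write $g_t=e^{2\sigma}|dz|^2$. Put $*d\sigma=\sigma_{x^1}dx^2-\sigma_{x^2}dx^1$, and let $d_M$ be the spatial differential. Then (T) says
$$\partial_t\sigma=-b,\qquad \partial_t(b\,\mathrm{vol})=K\,\mathrm{vol}=-d_M(*d\sigma).$$
Choose a primitive $A_0$ of $b_0\mathrm{vol}_{g_0}$ on $\widetilde M$, and define $A_t$ by $\partial_tA=-*d\sigma$. Then $d_MA=b\,\mathrm{vol}$ for all $t$.

Let $D\subset\mathbb C$ be the open unit disc. Identify $(z,\zeta)\in\widetilde M\times\overline D$ with the tangent vector $v$ such that $dz(v)=e^{-\sigma}\zeta$. Thus $S\widetilde M=\{|\zeta|=1\}$. On $I\times\widetilde M\times\mathbb C^*$ define
$$\alpha=\frac{e^\sigma}{2}(\zeta^{-1}dz+\zeta\,d\bar z),\quad
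\beta=\frac{e^\sigma}{2i}(\zeta^{-1}dz-\zeta\,d\bar z),\quad
\psi=\frac{d\zeta}{i\zeta}+*d\sigma .$$
For fixed $t$ and $|\zeta|=1$ this is the coframe dual to $X,H,V$. We have $\alpha\wedge\beta=\mathrm{vol}$, and differentiating $\alpha\pm i\beta$ gives
$$d\alpha=-b\,dt\wedge\alpha+\psi\wedge\beta,\qquad d\beta=-b\,dt\wedge\beta-\psi\wedge\alpha. \tag{1}$$
Set
$$\kappa=\psi-b\alpha,\qquad \vartheta=\beta-dt,\qquad \Omega=\kappa\wedge\vartheta .$$
Since $dA=b\,\alpha\wedge\beta-dt\wedge *d\sigma$, equation (1) gives
$$\Omega=d\Big(\alpha-A+t\,\frac{d\zeta}{i\zeta}\Big). \tag{2}$$

The restriction of $\Omega$ to time $t$ extends the form $\omega_t$ on $S\widetilde M$, and we give it the same name. Explicitly, $\omega_t=\frac{e^\sigma}{2\zeta^2}\,\eta_1\wedge\eta_2$, where
$$\eta_1=dz-\zeta^2d\bar z,\qquad \eta_2=d\zeta+i\zeta*d\sigma-ibe^\sigma\zeta^2d\bar z . \tag{3}$$
For $|\zeta|<1$ these forms and their conjugates are a coframe. Declaring $\eta_1,\eta_2$ to be of type $(1,0)$ defines an almost complex structure $J_t$ on the *twistor space* $Z=\widetilde M\times D$. The fibres $\mu\mapsto(x,\mu)$ are holomorphic, and $\omega_t$ is a nondegenerate $(2,0)$-form away from $\zeta=0$.

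Let $L$ be the real vector field on $I\times\widetilde M\times\overline D$ given by
$$\dot t=1,\qquad \dot z=\frac{2ie^{-\sigma}\zeta}{1+|\zeta|^2},\qquad
\dot\zeta=-i\zeta\,(*d\sigma)(\dot z)-b\,\zeta\,\frac{1-|\zeta|^2}{1+|\zeta|^2}. \tag{4}$$
It is the sum of $\partial_t$, the horizontal lift of $2iv/(1+|v|^2)$, and a radial field. It is invariant under deck transformations, and it equals $\partial_t+H$ on $|\zeta|=1$. As $M$ is compact, its flow from time $0$ to time $t$ is a diffeomorphism $\Phi_t$ of $\widetilde M\times\overline D$ for every $t\in I$. This map fixes $\{\zeta=0\}$ pointwise and induces an isotopy of $SM$.

**Proposition 3.1.** *We have $\Phi_t^*\omega_t=\omega_0$, and $\Phi_t:(Z,J_0)\to(Z,J_t)$ is holomorphic. More precisely, the map $(t,x,\mu)\mapsto\Phi_t^{-1}(x,\mu)$ pulls $\omega_0$ back to $\Omega$.*

*Proof.* Put $r=(1-|\zeta|^2)/(1+|\zeta|^2)$. From (4) we get $\alpha(L)=ir$, $\beta(L)=1$ and $\psi(L)=ibr$. Hence $\kappa(L)=\vartheta(L)=0$, so $i_L\Omega=0$. By (2), $\Omega$ is closed. It is therefore the pullback of its restriction to $t=0$ under projection along $L$.

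The complex kernel of $\omega_t$ is $T^{0,1}Z$. So $\Phi_t$ is holomorphic off $\{\zeta=0\}$, and everywhere by continuity. ∎

On $|\zeta|=1$, equation (1) and $\mathcal L_L\Omega=0$ give
$$\mathcal L_L\vartheta=-b\vartheta,\qquad \mathcal L_L\kappa\equiv b\kappa \pmod\vartheta,\qquad \mathcal L_L\alpha=-2b\alpha-\kappa. \tag{5}$$

## 4. The holomorphic discs

From now on $(g_0,b_0)$ is Anosov, and $A_0$ is chosen as in (F3). For $x\in\widetilde M$ and $0<t\in I$ define the $J_0$-holomorphic disc
$$u_{x,t}:\overline D\to\widetilde M\times\overline D,\qquad u_{x,t}(\mu)=\Phi_t^{-1}(x,\mu).$$

By (3), any $J_0$-holomorphic map $\mu\mapsto(z,\zeta)\in Z$ satisfies
$$z_{\bar\mu}=\zeta^2\,\overline{z_\mu}, \tag{6}$$
and $|\zeta_{\bar\mu}|\le C|\zeta|$ locally. Differentiating (6) in $\mu$ shows that $f=z_\mu$ satisfies $(1-|\zeta|^2)|f_{\bar\mu}|\le|(\zeta^2)_\mu|\,|f|$. So (F8) applies to both $\zeta$ and $z_\mu$.

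**Lemma 4.1.** *Write $u=u_{x,t}=(z,\zeta)$.*

(i) *We have $u(0)=(x,0)$. The function $\zeta$ vanishes only at $0$, and*
$$\zeta(\mu)=R(x,t)\,\mu+O(|\mu|^2),\qquad R(x,t)=e^{\sigma(x,0)-\sigma(x,t)}.$$

(ii) *Let $\delta$ be one of $\partial_{x^1},\partial_{x^2},\partial_t$, and let $\xi=\delta u_{x,t}$. Then*
$$\omega_0(\partial_\mu u,\xi)=\frac1{i\mu}\Big(\frac{e^{\sigma(x,t)}}{2i}\big(\mu^{-1}dz(\delta)-\mu\,d\bar z(\delta)\big)-dt(\delta)\Big).$$

(iii) *The function $z_\mu$ has no zeros on $\overline D$.*

(iv) *The set $z(\overline D)$ lies within $g_0$-distance $Ct$ of $x$, where $C$ depends only on $(g_0,b_0)$.*

*Proof.* Part (i) follows from (4), because $\dot z=O(|\zeta|)$ and $\dot\zeta=-b\zeta+O(|\zeta|^2)$. By Proposition 3.1, the left side of (ii) equals $\Omega(\partial_\mu,\delta)=\kappa(\partial_\mu)\vartheta(\delta)$, which is the right side.

(iii) For $0\le s\le t$ let $c_s(\theta)=\Phi_s(u(e^{i\theta}))$, viewed as a loop at time $s$. Put $n=\vartheta(c_s')$, $k=\kappa(c_s')$ and $a=\alpha(c_s')$. The loop $c_t$ is a fibre, so $(n,k,a)=(0,1,0)$ at $s=t$. By (5),
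$$n\equiv0,\qquad \partial_sk=bk,\qquad \partial_sa=-2ba-k.$$
Hence $k>0$ throughout, and $a>0$ for $s<t$. At $s=0$ this says that $z_\theta=ae^{-\sigma}\zeta$ on $\partial D$, with $a>0$.

On the other hand, (6) gives $z_\theta=2\zeta\,\mathrm{Re}(i\mu\bar\zeta z_\mu)$ on $\partial D$. So $\mathrm{Re}(i\mu\bar\zeta z_\mu)>0$ there. Since $\zeta$ has winding number one, $z_\mu$ has winding number zero. By (F8) it has no zeros.

(iv) The cylinder swept out by the loops $c_s$ is tangent to $L$, so $\Omega$ vanishes on it. By (2) and Stokes' theorem, $\int_{c_0}(\alpha-A_0)=2\pi t$. Since $n=0$ and $a>0$, the integral $\int_{c_0}\alpha$ is the length of $z|_{\partial D}$. This length is therefore at most $2\pi t/(1-\sup|A_0|)$.

So $z(\partial D)$ lies in a closed ball of radius $O(t)$ for the conformal hyperbolic metric. By (6) and (iii), the Jacobian $(1-|\zeta|^4)|z_\mu|^2$ of $z$ is positive in $D$. Thus $z$ is open on $D$, and $z(\overline D)$ lies in the same ball. This ball contains $x=z(0)$. ∎

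Formula (ii) contains no derivative of $\sigma$. This is what will turn compactness of the discs into a gradient estimate.

## 5. Collapsing the boundary of the twistor space

The structure $J_0$ degenerates at $|\zeta|=1$. We remove the degeneracy by collapsing the orbits of the flow. This section concerns only the initial system.

**Proposition 5.1.** *Let $U\Subset\widetilde M$ be an open ball. There are an exact symplectic 4-manifold $(\widehat Z,d\lambda)$, a tame almost complex structure $J$, a Lagrangian submanifold $\Lambda$, and a smooth map $\Pi:U\times\overline D\to\widehat Z$ with the following properties.*

(a) *$\Pi$ is a holomorphic open embedding of $(U\times D,J_0)$ in $\widehat Z\setminus\Lambda$, and it maps $U\times\partial D$ into $\Lambda$.*

(b) *$\lambda|_\Lambda=dq$ for a smooth map $q:\Lambda\to\mathbb R/2\pi\mathbb Z$, and $q\circ\Pi$ has degree one on each circle $\{x\}\times\partial D$.*

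(c) *There is a smooth plurisubharmonic function $\hat\rho$ on $\widehat Z$ that vanishes on $\Lambda$ and is negative on $\Pi(U\times D)$.*

*Proof.* Fix a ball $U'$ with $U\Subset U'\Subset\widetilde M$.

**Step 1: the orbit space.** By (F1), the flow on $S\widetilde M$ is free and proper, and its orbit space $\mathcal O$ is a smooth open cylinder. Identify $\mathcal O$ with $\mathbb R^2\setminus\{0\}$. Let $p:S\widetilde M\to\mathcal O$ be the projection, and put $Y=Vp\in\mathbb R^2\setminus\{0\}$.

By (F2), projection to a fixed fibre along weak stable leaves defines a $C^1$ map $q_0:\mathcal O\to\mathbb R/2\pi\mathbb Z$. It satisfies $dq_0(Y)>0$, and $q_0\circ p$ has degree one on fibres.

We have $FY=-Hp$, which is linearly independent of $Y$. So along an orbit the direction of $Y$ rotates with nonzero speed. It also stays in the fixed half-plane $\{dq_0>0\}$, so it never repeats. Therefore
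$$v\mapsto\big(p(v),\,Y(v)/|Y(v)|\big) \tag{7}$$
is an open embedding of $S\widetilde M$ in $\mathbb R^2\times S^1$.

Choose a smooth map $q$ homotopic to $q_0$ with $dq(Y)>0$ over $\overline{U'}$.

**Step 2: an almost holomorphic chart.** Write $\zeta=e^{i\theta-s}$. By Borel's lemma there is a smooth $\mathbb C^2$-valued map $W$ on $\{0\le s<1\}$ with Taylor series $\sum_k(is)^kV^kp/k!$ at $s=0$. Call a function *flat* if it vanishes to infinite order at $s=0$. Then $\partial_{\bar\zeta}W$ is flat.

The common kernel of $\eta_1,\eta_2$ is spanned by $\partial_{\bar\zeta}$ and a vector field
$$F^{\mathbb C}=e^{-\sigma}(\zeta\partial_z+\zeta^{-1}\partial_{\bar z})+m(z,\zeta)\partial_\zeta ,$$
with $m$ holomorphic in $\zeta$. This field commutes with $\partial_{\bar\zeta}$, and it equals $F$ modulo $\partial_{\bar\zeta}$ at $s=0$. Hence $F^{\mathbb C}W$ vanishes at $s=0$ and has flat $\bar\zeta$-derivative. So it is flat. Consequently $dW$ is a smooth combination of $\eta_1$ and $\eta_2$, plus a flat form.

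We have $W=p+isY+O(s^2)$. In the polar coordinates
$$\big(\mathrm{Re}\,w,\ \mathrm{Im}\,w/|\mathrm{Im}\,w|,\ |\mathrm{Im}\,w|\big)$$
on $\mathbb C^2$, the map $W$ is smooth up to $s=0$. There it restricts to (7) and has invertible differential. So for small $\varepsilon$ it embeds $SU'\times[0,\varepsilon)$ as an open subset of $\mathbb R^2\times S^1\times[0,\infty)$.

The tensors $J_0$ and $(dW)^{-1}$, and their derivatives, grow at most polynomially in $1/s$. Hence $W_*J_0-i=(dW\circ J_0-i\,dW)(dW)^{-1}$ is flat.

Write the $(0,1)$-space of $W_*J_0$ as the graph of a matrix over the standard $(0,1)$-space. Multiply this flat matrix by a cutoff function on $\mathbb R^2\times S^1$. We take the cutoff compactly supported in the image of $SU'$ under (7), and equal to one near the image of $S\overline U$. A flat function in polar coordinates is smooth on $\mathbb C^2$. We obtain a smooth almost complex structure $J'$ near $\mathbb R^2\subset\mathbb C^2$. It is standard to infinite order along $\mathbb R^2$, and $W$ is $(J_0,J')$-holomorphic over $U$ after shrinking $\varepsilon$.

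**Step 3: gluing.** Let $\Lambda\Subset\mathcal O$ be an open set containing $p(S\overline{U'})$. Define
$$\rho(w)=|\mathrm{Im}\,w|^2-dq_{\mathrm{Re}\,w}(\mathrm{Im}\,w).$$
Because $dq$ is closed, the Levi form of the second term vanishes on $\mathcal O$. So $\rho$ is strictly $J'$-plurisubharmonic near $\overline\Lambda$. Shrink $\varepsilon$ so that, on the collar $S\overline U\times(0,\varepsilon)$, the function $\rho\circ W$ is strictly plurisubharmonic and at most $-cs$ for some $c>0$.

Choose $\epsilon_1>0$ with $\rho\circ W<-3\epsilon_1$ for $s\ge\varepsilon/2$. Let $\Theta$ be smooth, convex and nondecreasing, equal to the identity on $[-\epsilon_1,\infty)$ and constant on $(-\infty,-3\epsilon_1]$. Then $\Theta(\rho\circ W)$ extends by a constant to a negative plurisubharmonic function $\hat\rho$ on $U\times D$.

Let $N=\{\mathrm{Re}\,w\in\Lambda,\ |\mathrm{Im}\,w|<\epsilon_2\}$. Take $\epsilon_2$ so small that $J'$ is defined on $N$, and $\rho$ is strictly plurisubharmonic and greater than $-\epsilon_1/4$ there. Form $\widehat Z$ from $U\times D$ and $N$ by identifying a point of the collar with its image under $W$ whenever that image lies in $N$.

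The overlap lies in $\{s<\varepsilon/2\}$. So the graph of the identification is closed, and $\widehat Z$ is Hausdorff. The structures $J_0$ and $J'$ glue to a structure $J$. Extend $\hat\rho$ by $\rho$ on $N$. Let $\Pi$ be the inclusion of $U\times D$, extended by $p$ on the boundary. It equals $W$ near the boundary, so it is smooth. This proves (a) and (c).

**Step 4: the symplectic form.** By (6), the form $dx^1\wedge dx^2$ is nonnegative on complex lines in $TZ$ and vanishes only on vertical ones. On vertical lines, $i\,d\zeta\wedge d\bar\zeta$ is positive. So for large $C$ the exact form
$$d\lambda_0=i\,d\zeta\wedge d\bar\zeta+C\,dx^1\wedge dx^2$$
tames $J$ on the set $\{\hat\rho\le-\epsilon_1/2\}$, which is relatively compact in $Z$.

Let $\chi_1$ be a smooth function of $\hat\rho$, equal to one on this set and to zero where $\hat\rho\ge-\epsilon_1/4$. Put
$$\lambda=-d\hat\rho\circ J+\epsilon_3\,\chi_1\lambda_0 .$$
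The function $\hat\rho$ is plurisubharmonic everywhere, and strictly so where $\hat\rho\ge-\epsilon_1/2$. Hence $d\lambda$ tames $J$ for small $\epsilon_3>0$, and is therefore symplectic. Finally, $\lambda|_\Lambda=(-d\rho\circ J)|_\Lambda=dq$. So $\Lambda$ is Lagrangian and (b) holds. ∎

## 6. Proof of Theorem A

With $g_t=e^{2\varphi}g_0$, equation (T) becomes
$$\varphi_{tt}=e^{-2\varphi}(\Delta_{g_0}\varphi-K_{g_0})-2\varphi_t^2,\qquad \varphi|_{t=0}=0,\quad \varphi_t|_{t=0}=-b_0 .$$
This quasilinear wave equation has a unique smooth solution on a maximal interval $[0,T)$.

If $T<\infty$, then $|\varphi|+|\varphi_t|+|\nabla\varphi|$ is unbounded on $M\times[0,T)$. This is the usual continuation criterion when the principal coefficients depend only on $\varphi$. Indeed, with $a=e^{-2\varphi}$, the Moser estimate gives
$$\|[\nabla^k,a]\Delta\varphi\|_{L^2}\lesssim\|\nabla a\|_\infty\|\nabla\varphi\|_{H^k}+\|\nabla\varphi\|_\infty\|\nabla a\|_{H^k}.$$
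So a bound on $\varphi$ and its first derivatives yields a linear Gronwall inequality for every Sobolev energy.

Assume $T<\infty$. Let $x_n$ lie in a compact fundamental domain and let $t_n\in(0,T)$. Note that $R=e^{-\varphi}$. It suffices to show that, along a subsequence, $R$, $1/R$ and the first derivatives of $R$ are bounded at $(x_n,t_n)$.

By Lemma 4.1(iv), all discs $u_{x,t}$ with $x$ near the fundamental domain and $t<T$ lie over one compact set $P$. Apply Proposition 5.1 with $U\supset P$. Composing with $\Pi$, we regard these discs as smooth holomorphic maps $(\overline D,\partial D)\to(\widehat Z,\Lambda)$. Their images lie in the compact set $Q=\Pi(P\times\overline D)$. Put $u_n=u_{x_n,t_n}$.

**Step 1: a subsequence converges in $C^\infty(\overline D)$.** By Stokes' theorem and Proposition 5.1(b), every nonconstant holomorphic disc with boundary on $\Lambda$ has energy a positive multiple of $2\pi$. Each $u_n$ has energy exactly $2\pi$. There are no nonconstant holomorphic spheres, since the symplectic form is exact.

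The stable limit given by (F9) thus has exactly one nonconstant component. By stability it has no other components. So, along a subsequence, $u_n\circ m_n$ converges in $C^\infty(\overline D)$ for some automorphisms $m_n$ of $D$.

The points $u_n(0)=(x_n,0)$ stay away from $Q\cap\Lambda$. Hence $m_n^{-1}(0)$ stays in a compact subset of $D$, and the $m_n$ subconverge. We may therefore assume that $u_n\to u$ in $C^\infty(\overline D)$.

**Step 2: $R(x_n,t_n)$ has a positive limit, and $u$ is an immersion.** The function $\hat\rho\circ u$ is subharmonic, vanishes on $\partial D$, and is negative at $0$. So it is negative in $D$, which means that $u(D)\subset U\times D$. By Hopf's lemma its normal derivative does not vanish on $\partial D$. Hence $du\ne0$ on $\partial D$.

In $D$ write $u=(z,\zeta)$. The function $\zeta$ is not identically zero, since $|\zeta|\to1$ at $\partial D$. By (F8) its zeros are isolated and have positive index. Compare winding numbers on small circles with those for $u_n$, using Lemma 4.1(i). It follows that $\zeta$ vanishes only at $0$, and to order one. Thus
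$$R(x_n,t_n)\to R_\infty=\zeta_\mu(0)>0 .$$

In the same way, Lemma 4.1(iii) shows that $z_\mu$ either has no zeros in $D$ or vanishes identically. In the second case $z$ is constant by (6). Then $\zeta$ is a proper holomorphic self-map of $D$ with one simple zero at $0$, hence a rotation. In both cases $du$ does not vanish, so $u$ is an immersion of $\overline D$.

**Step 3: the derivatives of $R$ are bounded.** Fix $\delta\in\{\partial_{x^1},\partial_{x^2},\partial_t\}$, and let $\xi_n$ be the value of $\delta u_{x,t}$ at $(x_n,t_n)$. It is a section of $u_n^*T\widehat Z$, tangent to $\Lambda$ on $\partial D$, and it solves the linearized Cauchy–Riemann equation $D_{u_n}\xi_n=0$. Since $u_n\to u$ smoothly, the elliptic estimates for totally real boundary conditions [McS, Appendices B and C] give
$$\|\xi_n\|_{C^k}\le C_k\|\xi_n\|_{C^0} \tag{8}$$
with constants independent of $n$.

Suppose $\|\xi_n\|_{C^0}\to\infty$ along a subsequence. By (8), we may assume that $\xi_n/\|\xi_n\|_{C^0}$ converges smoothly to some $\xi\neq0$. This limit satisfies $D_u\xi=0$ and is tangent to $\Lambda$ on $\partial D$.

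By Step 2, $\sigma(x_n,t_n)$ is bounded. Lemma 4.1(ii) then gives $\omega_0(\partial_\mu u,\xi)=0$ for $0<|\mu|<1$. Since $\omega_0$ is a nondegenerate $(2,0)$-form, $\xi$ is tangent to the disc. As $u$ is an immersion, $\xi=du(\Xi)$ for a smooth vector field $\Xi$ on $\overline D$. This field has three properties.

- It is holomorphic, because $0=D_u(du(\Xi))=du(\bar\partial\Xi)$.
- It is tangent to $\partial D$, because $\Lambda$ is totally real.
- It vanishes at $0$, because $\xi_n(0)$ is bounded by Lemma 4.1(i).

Hence $\Xi=c\,\partial_\theta$ with $c$ real and nonzero, and
$$\partial_\mu\big(d\zeta(\xi)\big)(0)=icR_\infty\notin\mathbb R .$$
But Lemma 4.1(i) gives
$$\partial_\mu\big(d\zeta(\xi_n)\big)(0)=\delta R(x_n,t_n)\in\mathbb R . \tag{9}$$
This is a contradiction. So $\xi_n$ is bounded in $C^0$, and by (8) and (9) the numbers $\delta R(x_n,t_n)$ are bounded.

It follows that $T=\infty$. For negative times, use the symmetry $(t,b)\mapsto(-t,-b)$ of (T). The system $(g_0,-b_0)$ is Anosov, because the flip $v\mapsto-v$ conjugates its flow to the reversed flow of $(g_0,b_0)$.

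Proposition 3.1 supplies the isotopy $\Phi_t$. It maps orbits to orbits, and it preserves their direction by continuity in $t$. A smooth time change of an Anosov flow is Anosov, so every $(g_t,b_t)$ is Anosov. ∎

## 7. Rigidity

In this section $(g_1,b_1)$ and $(g_2,b_2)$ are arbitrary Anosov systems. Let $h$ be a smooth orbit equivalence from the first to the second, isotopic to the identity. Then
$$h^*\omega_2=c\,\omega_1\quad\text{for a constant }c>0. \tag{10}$$
Indeed, the two forms are closed and have the same kernel. Their ratio is therefore a first integral, and it is constant by transitivity. It is positive because $h$ preserves both the orientation of $SM$ and the direction of the flow.

The homothety $(g,b)\mapsto(c^2g,b/c)$ multiplies $\omega$ by $c$.

### Uniqueness at fixed flux

**Lemma 7.1.** *Let $\gamma$ be a closed orbit of an Anosov system, and let $d\tau=\omega$. Let $\gamma'$ be the tangent lift of a closed immersed curve, freely homotopic to $\gamma$ in $SM$. Then $\int_{\gamma'}\tau\ge\int_\gamma\tau$, with equality only if $\gamma'$ is an orbit.*

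*Proof.* Lift the homotopy to the cylindrical cover of $M$ associated with $\gamma$. By (F2), the weak stable leaf of $\gamma$ is the graph of a smooth unit vector field $E$ on this cover. The form $\omega$ vanishes on the leaf, so $dE^\flat=b\,\mathrm{vol}$. Thus $\alpha-\pi^*E^\flat$ differs from $\tau$ by a closed form, and it vanishes along $\gamma$. Therefore
$$\int_{\gamma'}\tau-\int_\gamma\tau=\int_{\gamma'}\big(1-\langle E,v\rangle\big)\,ds\ge0 .$$
Equality forces $\gamma'$ to be the lift of an integral curve of $E$, and such a lift is an orbit. ∎

**Proposition 7.2.** *If the two systems have the same flux and $c=1$ in (10), then they are isotopic.*

*Proof.* By (F4) we may assume $g_2=e^{2f}g_1$. Since the fluxes agree, $b_2\mathrm{vol}_2-b_1\mathrm{vol}_1=d\eta$ for a 1-form $\eta$. Choose a primitive $\tau_1$ of $\omega_1$. Then
$$\tau_2=\tau_1+(e^f-1)\alpha_1-\pi^*\eta$$
is a primitive of $\omega_2$. The form $h^*\tau_2-\tau_1$ is closed. By (F1) we can make it exact by adding a closed form to $\eta$. Corresponding closed orbits $\gamma_1$ and $\gamma_2=h(\gamma_1)$ then satisfy $\int_{\gamma_1}\tau_1=\int_{\gamma_2}\tau_2$.

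Lemma 7.1 for the second system gives
$$\int_{\gamma_1}\big(e^f-1-\eta(v)\big)\,ds=\int_{\gamma_1}\tau_2-\int_{\gamma_2}\tau_2\ge0 . \tag{11}$$
Apply (F6) and integrate against the Liouville measure. The term $\eta(v)$ is odd in $v$, so $\int_M(e^f-1)\,\mathrm{vol}_1\ge0$. Exchanging the two systems gives $\int_M(e^{-f}-1)e^{2f}\,\mathrm{vol}_1\ge0$. The sum of these inequalities is
$$-\int_M(e^f-1)^2\,\mathrm{vol}_1\ge0 .$$
Hence $f=0$.

The nonnegative function supplied by (F6) now has zero mean, so it vanishes. Thus (11) is an equality for every $\gamma_1$. By Lemma 7.1, every closed magnetic geodesic of the first system is also one of the second. These curves are dense in $M$, so $b_1=b_2$. ∎

### From spectra to smooth equivalence

**Lemma 7.3.** *Each of conditions (b) and (c) of Theorem B implies (a). In case (c), the constant in (10) is the given factor.*

*Proof.* By (F1) there is a bi-Hölder orbit equivalence $h$ homotopic to the identity. We first show that it carries the transverse measure $|\omega_1|$ to a multiple of $|\omega_2|$.

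*Case (b).* Finite invariant measures of the two flows correspond under $h$, through their transverse measures. Extend entropy and the positive Lyapunov exponent homogeneously to finite measures. The correspondence preserves entropy, by Abramov's formula. It preserves the exponent on periodic measures by (b), and hence on all measures by density. The multiples of Liouville measure are the only measures for which these two quantities agree [BR]. This proves the claim in case (b).

*Case (c).* By Livšic's theorem there is a continuous function $G$ such that
$$\int_{h(\ell)}\tau_2-c\int_\ell\tau_1=G(\ell(1))-G(\ell(0)) \tag{12}$$
for every orbit segment $\ell$. The form $\tau_i$ is closed on each weak leaf of the $i$-th flow. So both integrals are defined for any continuous path $\ell$ in a weak leaf, and they are invariant under leafwise homotopy with fixed endpoints.

A path in a weak stable or unstable leaf is leafwise homotopic to two orbit segments joined by an arbitrarily short leafwise arc. The contribution of that arc to (12) tends to zero with its length. So (12) holds for all paths in weak leaves.

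Sum (12) over the four sides of a small transversal rectangle bounded by weak leaves. By Stokes' theorem, the $\omega_2$-area of the corresponding rectangle is $c$ times the $\omega_1$-area of the original. This proves the claim in case (c), with the stated constant.

*Regularity.* We now use de la Llave's argument ([dlL]; see [GRH, §2.1]) on the orbit spaces. The induced map $\bar h:\mathcal O_1\to\mathcal O_2$ preserves the stable and unstable foliations, and it preserves area up to a constant. So it matches the conditional measures of area on the leaves, up to normalization. These measures have positive densities that are smooth along leaves and vary continuously with the leaf, together with all leafwise derivatives. Hence $\bar h$ and its inverse are locally uniformly smooth along both foliations. By Journé's lemma [J], $\bar h$ is a diffeomorphism.

It remains to lift $\bar h$ smoothly. Time makes each orbit in $S\widetilde M$ an affine line. Using a partition of unity on $SM$, approximate $h$ uniformly by a smooth equivariant map $h'$ covering $\bar h$. Let $h''(v)$ be the barycentre of $h'$ over the orbit segment of length one starting at $v$.

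The derivative of $h''$ along the flow is the time difference between the $h'$-images of the two ends of that segment. It is positive if $h'$ is close enough to $h$. So $h''$ is a smooth orbit equivalence homotopic to the identity. It is isotopic to the identity because $SM$ is Haken [Wa]. ∎

### Proofs of Theorems B, C and D

Along a solution of (T), the Gauss–Bonnet theorem gives
$$\frac{dB}{dt}=2\pi\chi,\qquad \frac{d}{dt}\mathrm{Area}=-2B. \tag{13}$$
So $B$ takes every real value exactly once. Moreover $\mathrm{Area}-B^2/(2\pi|\chi|)$ is constant, and it is positive because it equals the area when $B=0$. Hence $t\mapsto\nu$ is a diffeomorphism from $\mathbb R$ onto $(-1,1)$.

**Proof of Theorem B.** Theorem A gives (d)⇒(a). Condition (a) clearly implies (b). It also implies (c): by (10), we may take $\tau_1=c^{-1}h^*\tau_2$. Lemma 7.3 gives (b)⇒(a) and (c)⇒(a).

Assume (a). Rescale the second system so that $c=1$ in (10). By Theorem A and (13), we can evolve the first system by (T) until its flux equals that of the second. Then $h\circ\Phi_t^{-1}$ satisfies the hypothesis of Proposition 7.2, which gives (d). The last assertion follows because $t\mapsto\nu$ is bijective. ∎

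**Proof of Theorem C.** The first statement is Lemma 7.3 with $c=1$, followed by Proposition 7.2. In the exact case, it follows that $\phi^*A_2-A_1$ is closed. Its integral over every closed magnetic geodesic is zero. These curves represent all nontrivial free homotopy classes, so the form is exact. ∎

**Proof of Theorem D.** Let $(g_t,b_t)$ be the trajectory through $(g,b)$, and let $\ell_t$ be its marked length spectrum. By (F7) and Theorem B, an isospectral system is isotopic to $(c^2g_t,b_t/c)$, where $c\,\ell_t=\ell_0$. The normalized flux determines $t$, and then this relation determines $c$. It remains to show that the closed set
$$\mathcal T=\{t:\ \ell_t\text{ is proportional to }\ell_0\}$$
has no accumulation point.

Let $\gamma$ be a closed orbit and put $\gamma_t=\Phi_t(\gamma)$. The form $\kappa$ vanishes along $\gamma_t$, so (5) and (T) give
$$\frac{d}{dt}\ell_t(\gamma)=-2\int_{\gamma_t}b\,\alpha,\qquad
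\frac{d^2}{dt^2}\ell_t(\gamma)=-2\int_{\gamma_t}(K+Hb)\,\alpha .$$
Suppose $t_*$ is an accumulation point of $\mathcal T$. Every ratio $\ell_t(\gamma)/\ell_t(\gamma')$ is constant on $\mathcal T$, so its first two derivatives vanish at $t_*$. Hence $\dot\ell=c_1\ell$ and $\ddot\ell=c_2\ell$ at $t_*$, with constants $c_1,c_2$ independent of $\gamma$.

By (F5), the first identity forces $b_{t_*}$ to be constant. The second then forces the curvature of $g_{t_*}$ to be constant. By uniqueness for (T), the whole trajectory is homogeneous, contrary to the hypothesis. ∎
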